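\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\newcommand{\Real}{\mathbb R}
\newcommand{\Rn}{\Real^n}
\newcommand{\Binf}{\mathbf B_\infty}
\newcommand{\A}{\mathcal A}
\newcommand{\Bes}{\mathscr B}
\newcommand{\Esp}{\mathscr E}
\newcommand{\Lsp}{\mathscr L}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\zin}{z_{\mathrm{in}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}

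\title[The sharp local theory of ideal MHD]{Ideal MHD with a variable magnetic field:\\ the sharp local theory in Sobolev spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider ideal incompressible magnetohydrodynamics on $\Rn$, $n\ge2$, with a magnetic field tending to a nonzero constant at infinity. For every $0<s\le n/2+1$ we determine the $H^s$ data near which the Cauchy problem is well posed. If $s>(n+1)/2$ and the initial magnetic field has no zero, we prove existence, unconditional uniqueness and continuous dependence, with a lifespan controlled by the norm of the datum and the minimum of the field strength. No smallness is assumed, and well-posedness extends to the endpoint space $B^{(n+1)/2}_{2,1}$. In all remaining cases, including $s=(n+1)/2$, we prove norm inflation at the datum. This removes the assumption of a constant initial field from the results of Zhang and Giardi, and shows that their exponent is optimal.
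\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The velocity $v$, magnetic field $B$ and total pressure $p$ of an inviscid, incompressible and perfectly conducting fluid in $\Rn$, $n\geq 2$, satisfy
\begin{equation}\label{eq:mhd}\tag{MHD}
\begin{cases}
\partial_tv+v\cdot\nabla v-B\cdot\nabla B+\nabla p=0,\\
\partial_tB+v\cdot\nabla B-B\cdot\nabla v=0,\\
\Div v=\Div B=0.
\end{cases}
\end{equation}
We fix a vector $\Binf\in\Rn\setminus\{0\}$ and consider divergence-free data $(v_0,B_0)$ with $v_0,\,B_0-\Binf\in H^s(\Rn)$. The problem is classically well posed for $s>\frac n2+1$. Our purpose is to settle what happens for all smaller positive $s$. The answer is as follows, and precise statements are given in \S\ref{ssec:main}.

\begin{theorem}[the dichotomy]\label{thm:short}
Let $n\ge2$ and $0<s\le\frac n2+1$, and let $(v_0,B_0)$ be as above. If
\[
 s>\frac{n+1}2\qquad\text{and}\qquad B_0(x)\ne0\quad\text{for all }x\in\Rn,
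\]
then \eqref{eq:mhd} is locally well posed in $H^s$, in the sense of Hadamard, on a neighbourhood of $(v_0,B_0)$. Otherwise there are smooth solutions which start arbitrarily close to $(v_0,B_0)$ in $H^s$ and become arbitrarily large in $H^s$ in an arbitrarily short time.
\end{theorem}

\textbf{Notation.} We work with the Els\"asser variables and their transport operators,
\[
 Z^\pm:=v\pm B,\qquad z^\pm:=Z^\pm\mp\Binf,\qquad \A^\pm:=\partial_t+Z^\pm\cdot\nabla .
\]
We write $z=(z^+,z^-)$, and $\zin$ for the pair determined by $(v_0,B_0)$. The norm of a pair is the sum of the norms of its entries. Let $\QQ:=\nabla\Delta^{-1}\Div$ and $\PP:=\mathrm{Id}-\QQ$. Then \eqref{eq:mhd} becomes
\begin{equation}\label{eq:els}
 \A^\mp z^\pm+\nabla p=0,\qquad \Div z^\pm=0,\qquad
 p=(-\Delta)^{-1}\Div\Div(z^+\otimes z^-).
\end{equation}
A \emph{solution} on $[0,T]$ is a bounded pair $z\in C([0,T];L^2)$ which satisfies \eqref{eq:els} in distributions. In this class \eqref{eq:els} is equivalent to the usual weak formulation of \eqref{eq:mhd}. A solution is \emph{smooth} if it belongs to $C^\infty([0,T];H^\infty)$, where $H^\infty=\bigcap_mH^m$. We abbreviate the norms of $L^r(\Rn)$ and $L^2([0,T]\times\Rn)$ by $\|\cdot\|_r$ and $\|\cdot\|_{L^2_{t,x}}$, and write $dX$ for the Jacobian matrix of a map $X$.

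\medskip
\textbf{Earlier work.} The energy method, with the commutator estimate of Kato and Ponce \cite{KP}, gives
\begin{equation}\label{eq:classical}
 \frac d{dt}\|z\|_{H^s}\lesssim\|\nabla z\|_\infty\|z\|_{H^s},
\end{equation}
and hence local well-posedness for $s>\frac n2+1$; see for instance \cite{CMZ}. The background field contributes only a skew-adjoint term with constant coefficients and plays no role there. We shall use from this theory that a divergence-free $H^\infty$ datum generates a unique smooth solution, which can be continued as long as $\|\nabla z\|_\infty$ stays bounded.

Zhang \cite{Zhang} discovered that a nonzero constant initial field saves half a derivative. In Lagrangian coordinates the system is then a one-dimensional wave equation with a null form, and Zhang solved the resulting Lagrangian problem for $v_0\in H^s$, $s>\frac{n+1}2$, $2\le n\le4$. Giardi \cite{Giardi} proved existence and uniqueness for \eqref{eq:mhd} itself, in every dimension, for $B_0\equiv\Binf$ and $\frac{n+1}2<s\le\frac n2+1$. That theorem is the closest predecessor of ours. Its lifespan depends on the frequency profile of $v_0$, unless $v_0$ has additional regularity along $\Binf$, and it does not assert continuous dependence. It also cannot be iterated, since $B(t)$ does not remain constant. Both papers use Bourgain spaces built on the operator $\Binf\cdot\nabla$, and the case of a variable initial field is posed as an open problem in \cite{Giardi}.

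The gain comes from the fact that $z^+$ and $z^-$ travel in opposite directions along the field and interact only with each other. This mechanism goes back to the global results for small localised data of Bardos, Sulem and Sulem \cite{BSS}. See also Cai and Lei \cite{CL}, and He, Xu and Yu \cite{HXY}, who use energy fluxes through the characteristic hypersurfaces of $\A^\pm$. We use the same mechanism in physical space, where the field need not be straight.

On the negative side, Bourgain and Li \cite{BL} proved strong ill-posedness of the Euler equations in $H^{n/2+1}$ for $n=2,3$, and Luo \cite{Luo} proved norm inflation in $H^s(\Real^3)$ for $0<s<\frac52$. In the latter range Wan, Ye and Yin \cite{WYY} obtained inflation of the magnetic field for \eqref{eq:mhd} near the state $v=B=0$. These results have no background field. We know of no earlier result which decides whether the exponent $\frac{n+1}2$ can be lowered when $B_0\equiv\Binf\neq0$.

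\medskip
\textbf{Function spaces.} Throughout,
\[
 s_*:=\frac{n+1}2 .
\]
Let $\varphi$ be a smooth radial function with $0\le\varphi\le1$, equal to $1$ on $\{|\xi|\le1\}$ and to $0$ on $\{|\xi|\ge2\}$. Put $S_k:=\varphi(2^{-k}D)$, $P_0:=S_0$, and $P_k:=S_k-S_{k-1}$ for $k\ge1$. We write $z_k^\pm:=P_kz^\pm$, and all frequency indices are nonnegative. The norm of $B^\sigma_{r,q}$ is the $\ell^q$ norm of the sequence $2^{k\sigma}\|P_ku\|_r$, so that $B^s_{2,2}=H^s$. We refer to \cite{BCD} for Bernstein's inequality and the basic properties of these spaces. The endpoint space and its Chemin--Lerner version are
\[
 \Bes:=B^{s_*}_{2,1},\qquad
 \|u\|_{\Bes_T}:=\sum_{k}2^{ks_*}\|P_ku\|_{L^\infty(0,T;L^2)} .
\]
The space $\Bes$ is an algebra and embeds in $H^1\cap C^{1/2}$. For $s>s_*$ we have $H^s\subset\Bes$ and $L^\infty(0,T;H^s)\subset\Bes_T$. If $B_0-\Binf\in\Bes$, then $B_0$ is continuous and tends to $\Binf$ at infinity. It therefore has no zero if and only if $\inf|B_0|>0$.

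\subsection{The main results}\label{ssec:main}
For $R,\kappa>0$ let $\mathcal D_{R,\kappa}$ be the set of divergence-free data with
\[
 \|\zin\|_{\Bes}\le R,\qquad \inf_{\Rn}|B_0|\ge\kappa .
\]

\begin{theorem}[well-posedness for a field without zeros]\label{thm:wp}
Let $n\ge2$. There is $c=c(n)>0$ with the following property. Let $\Esp$ be either $\Bes$ or $H^s$ with $s>s_*$, let $R,\kappa>0$, and set
\begin{equation}\label{eq:lifespan}
 T:=c\,\kappa R^{-2}.
\end{equation}
Every $\zin\in\mathcal D_{R,\kappa}\cap\Esp$ is the datum of a solution $z\in\Bes_T$ such that:
\begin{enumerate}
\item $z,p\in C([0,T];\Esp)$, $|B|\ge\kappa/2$, and $\sup_t\|z(t)\|_{\Esp}\le C\|\zin\|_{\Esp}$ with $C=C(n,\Esp)$;
\item there is a volume-preserving flow $X$, with $X(t)$ and $X(t)^{-1}$ both $2$-Lipschitz, such that
\[
 X(0)=\mathrm{id},\qquad\partial_tX=v\circ X,\qquad B\circ X=(dX)B_0\quad\text{a.e.};
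\]
\item the energy $\frac12\int(|v|^2+|B-\Binf|^2)$ and the cross helicity $\int v\cdot(B-\Binf)$ are constant;
\item if $T'\le T$, any solution in $\Bes_{T'}$ with the same datum equals $z$ on $[0,T']$. In particular uniqueness holds in $L^\infty(0,T';H^s)$ for each $s>s_*$;
\item the map $\zin\mapsto z$ is continuous from $\mathcal D_{R,\kappa}\cap\Esp$, with the norm of $\Esp$, to $C([0,T];\Esp)$. Any two of these solutions satisfy
\[
 \|\tilde z-z\|_{L^\infty(0,T;L^2)}\le2\|\tilde z(0)-z(0)\|_2 .
\]
\end{enumerate}
\end{theorem}

The lifespan \eqref{eq:lifespan}, the endpoint space and clause (5) improve on \cite{Giardi} already for $B_0\equiv\Binf$. For a perturbation of small size $\eps$ of the constant state, \eqref{eq:lifespan} is of order $|\Binf|\eps^{-2}$, whereas \eqref{eq:classical} gives $\eps^{-1}$. No spatial weight is needed for this. The theorem can also be iterated. If the maximal solution with nowhere vanishing field lives on $[0,T^*)$ and $T^*<\infty$, then
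\begin{equation}\label{eq:rate}
 \frac{\|z(t)\|_{\Bes}^2}{\inf|B(t,\cdot)|}\ge\frac c{T^*-t}\qquad(0\le t<T^*).
\end{equation}

To state the converse, call a divergence-free datum $\zin\in H^s$ an \emph{inflation point} of $H^s$ if for every $\eps>0$ there are $t_*\in(0,\eps]$ and a smooth solution $z$ on $[0,t_*]$ with
\begin{equation}\label{eq:inflation}
 z(0)\in C_c^\infty,\qquad\|z(0)-\zin\|_{H^s}\le\eps,\qquad\|z(t_*)\|_{H^s}\ge\eps^{-1}.
\end{equation}
Near such a point the solution map has no bounded extension with values in $L^\infty(0,T;H^s)$, for any $T>0$. In particular it has no extension which is continuous at that point.

\begin{theorem}[classification of the inflation points]\label{thm:ill}
Let $n\ge2$ and $s>0$. A divergence-free datum $\zin\in H^s$ is an inflation point of $H^s$ if and only if one of the following holds:
\begin{enumerate}
\item[(a)] $s\le\frac{n+1}2$;
\item[(b)] $\frac{n+1}2<s\le\frac n2+1$ and $B_0$ vanishes at some point.
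\end{enumerate}
In case \textup{(a)}, if $B_0-\Binf\in C_c^\infty$, the solutions in \eqref{eq:inflation} can be chosen with initial magnetic field exactly $B_0$.
\end{theorem}

The last assertion shows that the range $s>\frac{n+1}2$ of \cite{Zhang,Giardi} is optimal for well-posedness even within the class $B_0\equiv\Binf$. Theorem~\ref{thm:short} follows from Theorems~\ref{thm:wp} and~\ref{thm:ill}.

\subsection{Overview of the proof}

\textbf{Transversality.} Let $X^\pm$ be the flows of $Z^\pm$. Where a trajectory of $X^+$ meets one of $X^-$, their relative velocity is $2B$. A bound $R$ in $\Bes$ controls $Z^\pm$ in $C^{1/2}$ and $\nabla p$ in $L^\infty$. This is enough to show that, up to time $c\kappa R^{-2}$, two such trajectories spend a time $O(\rho/\kappa)$ within distance $\rho$ of each other. No Lipschitz bound is used. Now $z^+$ is carried by $X^-$, so along a trajectory of $X^+$ it behaves like the restriction of a fixed function to a curve. Restriction to a curve costs $\frac{n-1}2$ derivatives in $L^2$, and we obtain
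\begin{equation}\label{eq:heur}
 \int_0^T|\nabla z^\pm(t,X^\pm(t,y))|^2\,dt\lesssim R^2/\kappa .
\end{equation}
This bound takes over the role of $\|\nabla z\|_\infty$ in \eqref{eq:classical}.

\medskip
\textbf{Uniqueness.} We prove \eqref{eq:heur} for every solution in $\Bes_T$, and not only for limits of smooth ones. To compare two solutions, we transport one component of their difference by a flow of the first solution and the other component by a flow of the second. Each source term is then controlled by \eqref{eq:heur} for a single solution, and the flows of different solutions never have to be compared.

\medskip
\textbf{Norm inflation.} We follow the principle of Bourgain and Li \cite{BL}: a lacunary sum with small critical norm produces a large deformation, which raises the frequency of a wave packet. In case (a) the sum is a thin jet parallel to $\Binf$. Its profile depends on $n-1$ variables, for which the critical exponent is $\frac{n-1}2+1=s_*$. The packet travels inside the jet and is sheared for a fixed time, while all other interactions are non-resonant. In case (b) we add a hyperbolic strain at the zero of $B_0$, to $z^-$ only. As $z^-$ does not interact with itself, the solution lives long enough, and its deformation can be read off from the initial field lines.

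\subsection{What is left open}
It is conjectured in \cite{Giardi} that for $n=3$ a positive lower bound on $|B|$ is by itself enough to continue a solution. We prove only \eqref{eq:rate}. At the endpoint our uniqueness class is $\Bes_T$, which is smaller than $L^\infty(0,T;\Bes)$. We do not study analogues for a variable field of the Bourgain-space bounds on $dX$ obtained in \cite{Giardi}. Finally, Theorem~\ref{thm:ill} concerns the solution map, and does not decide which individual inflation points have an $H^s$ solution.

\section{Ideal MHD as a Pair of Transport Equations}

This section collects the structural facts used in both halves of the paper. If $u,w\in H^1\cap L^\infty$ are divergence-free, then
\begin{equation}\label{eq:sym}
 \QQ(u\cdot\nabla w)=\nabla\Delta^{-1}\Div\Div(u\otimes w)=\QQ(w\cdot\nabla u).
\end{equation}
In the pressure we may therefore always put the derivative on the lower frequency:
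\begin{equation}\label{eq:psplit}
 -\nabla p=\QQ(z^-\cdot\nabla z^+)=\sum_{j\le l}\QQ(z_l^-\cdot\nabla z_j^+)+\sum_{j<l}\QQ(z_l^+\cdot\nabla z_j^-).
\end{equation}
The second bound below is an endpoint form of the known doubling of H\"older regularity for the pressure, for which see \cite{CD}.

\begin{lemma}[pointwise bounds]\label{lem:pointwise}
There is $C_0=C_0(n)$ such that, if $z$ is divergence-free and $\|z\|_{\Bes}\le R$, then
\[
 |z^\pm(x)-z^\pm(x')|\le C_0R|x-x'|^{1/2},\qquad\|\nabla p\|_\infty\le C_0^2R^2 .
\]
\end{lemma}

\begin{proof}
The first bound is the embedding $\Bes\subset C^{1/2}$. Each term in \eqref{eq:psplit} has spectrum in $\{|\xi|\le2^{l+2}\}$. By Bernstein's inequality and the boundedness of $\QQ$ on $L^2$, its $L^\infty$ norm is at most a constant times
\[
 2^{ln/2}\|z_l\|_2\|\nabla z_j\|_\infty\lesssim2^{(j-l)/2}\big(2^{ls_*}\|z_l\|_2\big)\big(2^{js_*}\|z_j\|_2\big).
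\]
It remains to sum over $j\le l$.
\end{proof}

\textbf{The difference of two solutions.} Let $z,\tilde z\in\Bes_T$ be solutions, and mark by a tilde the objects attached to $\tilde z$. Set
\[
 \delta^\pm:=\tilde z^\pm-z^\pm,\qquad\pi:=\tilde p-p,\qquad G:=\delta^-\cdot\nabla\tilde z^+,\qquad H:=\delta^+\cdot\nabla z^- .
\]
Subtracting the equations and using \eqref{eq:sym}, we find
\begin{equation}\label{eq:diff}
\begin{gathered}
 \A^-\delta^+=-G-\nabla\pi,\qquad\tilde\A^+\delta^-=-H-\nabla\pi,\\
 \pi=(-\Delta)^{-1}\Div\Div(\tilde z^+\otimes\delta^-+\delta^+\otimes z^-),\qquad\nabla\pi=-\QQ(G+H).
\end{gathered}
\end{equation}
Note that the two transport operators belong to different solutions.

\begin{lemma}[flows and field lines]\label{lem:lines}
For a smooth solution, let $X$ and $X^\pm$ be the flows of $v$ and $Z^\pm$. Let $\Phi$ be the flow of the autonomous field $B_0$. Then
\[
 X(t)=X^+(t)\circ\Phi(-t),\qquad X^-(t)=X^+(t)\circ\Phi(-2t).
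\]
\end{lemma}

\begin{proof}
The induction equation can be written as $\A^+B=B\cdot\nabla Z^+$. Hence $B\circ X^+=(dX^+)B_0$. By the chain rule, $t\mapsto X^+(t,\Phi(-\theta t,y))$ is then an integral curve of $Z^+-\theta B$. Take $\theta=1$ and $\theta=2$.
\end{proof}

\textbf{The frequency-localised equations.} Applying $P_k$ to \eqref{eq:els} gives
\begin{equation}\label{eq:Fk}
 \A^\mp z_k^\pm=F_k^\pm:=[z^\mp\cdot\nabla,P_k]z^\pm-P_k\nabla p .
\end{equation}
The next lemma is the usual commutator estimate, arranged so that any bound for products of opposite waves can be inserted in it.

\begin{lemma}[the source term]\label{lem:source}
Let $z\in\Bes_T$ be a solution. Let $\mathcal N$ be either $L^2_{t,x}$, or $L^r(\Rn)$ at a fixed time with $1<r<\infty$. Suppose that $\nu,\Gamma,a_j^\pm\ge0$ satisfy
\begin{equation}\label{eq:hypprod}
 \big\||z_j^\pm(\cdot+h)|\,|z_l^\mp|\big\|_{\mathcal N}\le\Gamma(1+2^j|h|)\,2^{j\nu}a_j^\pm a_l^\mp
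\end{equation}
for both signs, all $j,l$ and all spatial translations $h\in\Rn$. Then
\begin{equation}\label{eq:source}
 \|F_k^+\|_{\mathcal N}+\|F_k^-\|_{\mathcal N}\lesssim\Gamma\sum_{l\ge k-4}\ \sum_{j\le l+8}2^{j(\nu+1)}\big(a_j^+a_l^-+a_j^-a_l^+\big),
\end{equation}
with a constant depending only on $n$ and $r$.
\end{lemma}

\begin{proof}
We have $\nabla z_j^\pm=\nabla S_{j+1}z_j^\pm$, and the kernel of $\nabla S_{j+1}$ is $2^{j(n+1)}\Theta(2^j\cdot)$ for a fixed Schwartz function $\Theta$. The norm of $\mathcal N$ is invariant under spatial translations. So Minkowski's inequality and \eqref{eq:hypprod} give, for $j\le l+8$ and $\beta\in\{0,1\}$,
\begin{equation}\label{eq:prodder}
 \big\||\nabla z_j^\pm(\cdot+h)|\,|\nabla^\beta z_l^\mp|\big\|_{\mathcal N}\lesssim\Gamma(1+2^j|h|)\,2^{j(\nu+1)}2^{l\beta}a_j^\pm a_l^\mp .
\end{equation}
By symmetry it suffices to treat $F_k^+$. In the commutator we decompose $z^-$ dyadically.

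\emph{Low frequencies of $z^-$.} If $j\le k-5$, only the pieces $z_l^+$ with $|l-k|\le2$ contribute to $[z_j^-\cdot\nabla,P_k]z^+$. With $\Theta_k$ the kernel of $P_k$,
\[
 [z_j^-\cdot\nabla,P_k]z_l^+(x)=\int_0^1\!\!\int\Theta_k(h)\,\big((h\cdot\nabla)z_j^-\big)(x-h+\theta h)\cdot\nabla z_l^+(x-h)\,dh\,d\theta .
\]
Since $\int|\Theta_k(h)||h|(1+2^j|h|)\,dh\lesssim2^{-k}$, estimate \eqref{eq:prodder} with $\beta=1$ bounds the norm of this term by $C\Gamma2^{j(\nu+1)}a_j^-a_l^+$.

\emph{High frequencies of $z^-$.} If $l\ge k-4$, inspection of the spectra gives
\[
 [z_l^-\cdot\nabla,P_k]z^+=z_l^-\cdot\nabla z_k^+-\sum_{j\le l+8}P_k(z_l^-\cdot\nabla z_j^+).
\]
We apply \eqref{eq:prodder} with $\beta=0$ and $h=0$ to each term.

\emph{The pressure.} The operator $P_k$ annihilates the terms of \eqref{eq:psplit} with $l<k-4$. The operators $P_k\QQ$ are uniformly bounded on $\mathcal N$, so \eqref{eq:prodder} with $\beta=0$ and $h=0$ applies to the other terms.
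\end{proof}

\section{Transversality and Bilinear Estimates}\label{sec:bilinear}

We call a solution on $[0,T]$ \emph{$(R,\kappa)$-admissible} if
\begin{equation}\label{eq:adm}
 \|z\|_{\Bes_T}\le R,\qquad\inf|B(0,\cdot)|\ge\kappa>0,\qquad TR^2\le c_1\kappa .
\end{equation}
The small constant $c_1=c_1(n)$ will be subject to three conditions, one in Proposition~\ref{prop:trans} and two in Proposition~\ref{prop:apriori}. In this section and the next, implicit constants depend only on $n$ unless indicated otherwise.

\subsection{Norms along the characteristics}
Let $z\in\Bes_T$ be a solution. The series $\sum_k z_k$ converges in $\Bes$ uniformly in time. Together with the equation this gives
\begin{equation}\label{eq:class}
 z\in C([0,T];\Bes)\cap C^1([0,T];L^2).
\end{equation}
Thus the fields $Z^\pm$ are bounded, continuous and divergence-free, with $\nabla Z^\pm\in L^\infty_tL^2_x$. By the theorem of DiPerna and Lions \cite[Section III]{DL}, such fields have flows $X^\pm$ in the following sense. Each $X^\pm(t,\cdot)$ preserves Lebesgue measure, and for almost every $y$ the curve $X^\pm(\cdot,y)$ is an integral curve of $Z^\pm$ starting from $y$. These curves are $C^1$, because $Z^\pm$ is continuous. For a continuous function $u$ on $[0,T]\times\Rn$ we define
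\[
 \|u\|_\pm:=\Big\|\sup_{0\le t\le T}|u(t,X^\pm(t,y))|\Big\|_{L^2_y}.
\]

\begin{lemma}[transport estimates]\label{lem:transport}
Let $u$ belong to the space in \eqref{eq:class}. For almost every $y$ and all $t$,
\begin{equation}\label{eq:chain}
 u(t,X^\pm(t,y))=u(0,y)+\int_0^t(\A^\pm u)(t',X^\pm(t',y))\,dt' .
\end{equation}
Moreover,
\begin{align}
 \|u\|_{L^\infty_tL^2_x}\le\|u\|_\pm&\le\|u(0)\|_2+T^{1/2}\|\A^\pm u\|_{L^2_{t,x}},\label{eq:lin}\\
 \|u\|_\pm^2&\le\|u(0)\|_2^2+2T^{1/2}\|u\|_{L^\infty_tL^2_x}\|\A^\pm u\|_{L^2_{t,x}}.\label{eq:quad}
\end{align}
\end{lemma}

\begin{proof}
Identity \eqref{eq:chain} holds for the $C^1$ functions $S_Nu$. As $N\to\infty$ we have $S_Nu\to u$ uniformly and $\A^\pm S_Nu\to\A^\pm u$ in $L^2_{t,x}$. Composition with $X^\pm$ is an isometry of $L^2_{t,x}$, so \eqref{eq:chain} follows along a subsequence. It implies \eqref{eq:lin}. It also gives
\[
 \sup_t|u(t,X^\pm(t,y))|^2\le|u(0,y)|^2+2\int_0^T\big(|u|\,|\A^\pm u|\big)(t,X^\pm(t,y))\,dt ,
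\]
and integration in $y$ yields \eqref{eq:quad}.
\end{proof}

\subsection{Opposite characteristics separate}

\begin{proposition}[transversality]\label{prop:trans}
Assume $c_1\le10^{-4}C_0^{-2}$. An $(R,\kappa)$-admissible solution satisfies $|B|\ge\kappa/2$ on $[0,T]\times\Rn$. For all $y,y'$ outside a null subset of $\Rn$ and all $\rho>0$,
\begin{equation}\label{eq:trans}
 \int_0^T\Big(1+\frac{|X^+(t,y)-X^-(t,y')|}\rho\Big)^{-2}dt\le\frac{2\rho}\kappa .
\end{equation}
\end{proposition}

\begin{proof}
Put $x^+(t):=X^+(t,y)$, $x^-(t):=X^-(t,y')$ and $d:=x^+-x^-$. We compare $\dot d$ with
\[
 U(t):=Z^+(t,x^-(t))-Z^-(t,x^+(t)),
\]
in which each field is evaluated on the curve that transports it. By \eqref{eq:els}, \eqref{eq:chain} and Lemma~\ref{lem:pointwise}, for $y,y'$ outside a null set,
\begin{equation}\label{eq:Uvar}
 |U(t)-U(t')|\le2C_0^2R^2T\le2\cdot10^{-4}\kappa\qquad(0\le t,t'\le T).
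\end{equation}
Since $\dot d=Z^+(t,x^+)-Z^-(t,x^-)$ and $2B=Z^+-Z^-$, the H\"older bound gives
\begin{equation}\label{eq:Uclose}
 \max\big\{|\dot d(t)-U(t)|,\ |2B(t,x^+(t))-U(t)|\big\}\le2C_0R|d(t)|^{1/2}.
\end{equation}

If $|d|>\kappa T$ on all of $[0,T]$, the integrand in \eqref{eq:trans} is at most $\rho/(\kappa T)$ and \eqref{eq:trans} holds. Suppose instead that $|d(t_0)|\le\kappa T$ for some $t_0$, and set $\beta:=\max\{\kappa,|U(t_0)|\}$. Consider an interval containing $t_0$ on which $|d|\le4\beta T$. There the right side of \eqref{eq:Uclose} is at most $4(C_0^2R^2T\beta)^{1/2}\le\beta/25$. With \eqref{eq:Uvar} we obtain
\begin{equation}\label{eq:straight}
 |\dot d(t)-U(t_0)|\le\frac\beta{20},\qquad|2B(t,x^+(t))-U(t_0)|\le\frac\beta{20}.
\end{equation}
The first inequality improves the assumed bound to $|d|\le\kappa T+\frac{21}{20}\beta T\le3\beta T$. By continuity, \eqref{eq:straight} holds on all of $[0,T]$.

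At $t=0$ the second inequality gives $|U(t_0)|\ge2\kappa-\beta/20$. This forces $\beta=|U(t_0)|\ge\frac{40}{21}\kappa$. Let $e:=U(t_0)/\beta$. Then $e\cdot\dot d\ge\frac{19}{20}\beta\ge\kappa$ on $[0,T]$. Using $\sigma=e\cdot d(t)$ as the variable, we bound the integral in \eqref{eq:trans} by $\kappa^{-1}\int_\Real(1+|\sigma|/\rho)^{-2}d\sigma=2\rho/\kappa$.

In this second case \eqref{eq:straight} also gives $|B(t_0,x^+(t_0))|\ge\frac{19}{40}\beta\ge\kappa/2$. For given $t_0$ and $y$, the set of $y'$ with $|d(t_0)|\le\kappa T$ has positive measure. Hence $|B(t_0,X^+(t_0,y))|\ge\kappa/2$ for almost every $y$. As $X^+(t_0)$ preserves measure and $B$ is continuous, $|B(t_0,\cdot)|\ge\kappa/2$ everywhere.
\end{proof}

The following consequence replaces the null-form estimates of \cite{Zhang,Giardi}. It gains half a derivative over Bernstein's inequality.

\begin{proposition}[trace and bilinear estimates]\label{prop:bilinear}
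Let $X^\pm$ be the flows of an $(R,\kappa)$-admissible solution. Let $u,w$ be continuous with $\|u\|_\pm,\|w\|_\mp<\infty$, and suppose that $u(t)$ has spectrum in $\{|\xi|\le2^{j+1}\}$ for every $t$. For $\alpha\in\{0,1\}$, $h\in\Rn$ and almost every $y$,
\begin{align}
 \|\nabla^\alpha u(t,X^\mp(t,y)+h)\|_{L^2(0,T)}&\lesssim\kappa^{-1/2}(1+2^j|h|)\,2^{j(\alpha+\frac{n-1}2)}\|u\|_\pm,\label{eq:trace}\\
 \big\||\nabla^\alpha u(\cdot+h)|\,|w|\big\|_{L^2_{t,x}}&\lesssim\kappa^{-1/2}(1+2^j|h|)\,2^{j(\alpha+\frac{n-1}2)}\|u\|_\pm\|w\|_\mp .\label{eq:bilinear}
\end{align}
\end{proposition}

\begin{proof}
Write $\nabla^\alpha u=\nabla^\alpha S_{j+1}u$ as a convolution. Apply Cauchy--Schwarz and the inequality $1+2^j|x-x'|\le(1+2^j|h|)(1+2^j|x+h-x'|)$. The result is
\[
 |\nabla^\alpha u(t,x+h)|^2\lesssim(1+2^j|h|)^2\,2^{j(2\alpha+n)}\int\frac{|u(t,x')|^2}{(1+2^j|x-x'|)^2}\,dx' .
\]
Take $x=X^\mp(t,y)$, substitute $x'=X^\pm(t,y')$, and bound $|u(t,X^\pm(t,y'))|$ by its supremum in $t$. Integrating in time and using \eqref{eq:trans} with $\rho=2^{-j}$ proves \eqref{eq:trace}. For \eqref{eq:bilinear}, substitute $x=X^\mp(t,y)$, bound $|w(t,X^\mp(t,y))|$ by its supremum in $t$, and apply \eqref{eq:trace} for each $y$.
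\end{proof}

\section{A Priori Estimates and Well-Posedness}\label{sec:wp}

\subsection{The endpoint estimate}
For an $(R,\kappa)$-admissible solution we set
\[
 a_k^\pm:=\|z_k^\pm\|_\mp,\qquad a_k:=a_k^++a_k^-,\qquad\mu_k:=2^{ks_*}a_k,\qquad\tau:=(T/\kappa)^{1/2}.
\]
Each $a_k$ is finite by \eqref{eq:lin}, and $\tau R\le c_1^{1/2}$. By \eqref{eq:bilinear}, hypothesis \eqref{eq:hypprod} holds with $\mathcal N=L^2_{t,x}$, $\nu=\frac{n-1}2$ and $\Gamma=C\kappa^{-1/2}$. Since $\nu+1=s_*$, Lemma~\ref{lem:source} gives
\begin{equation}\label{eq:Fbound}
 T^{1/2}\|F_k^\pm\|_{L^2_{t,x}}\lesssim\tau\sum_{l\ge k-4}a_l\sum_{j\le l+8}\mu_j .
\end{equation}
For a rough solution we do not yet know that $\sum\mu_k$ is finite. This is the reason for using the quadratic estimate \eqref{eq:quad} in the next proof.

\begin{proposition}[the endpoint estimate]\label{prop:apriori}
There is $C_1=C_1(n)\ge1$ such that, if $c_1$ is small enough, every $(R,\kappa)$-admissible solution satisfies
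\begin{equation}\label{eq:apriori}
 \|z\|_{\Bes_T}\le\sum_k\mu_k\le C_1\|z(0)\|_{\Bes}
\end{equation}
and, for almost every $y$,
\begin{equation}\label{eq:gradtrace}
 T^{1/2}\|\nabla z^\pm(t,X^\pm(t,y))\|_{L^2(0,T)}\le\tfrac18 .
\end{equation}
\end{proposition}

\begin{proof}
\emph{A crude bound.} We may write $F_k^\pm=z^\mp\cdot\nabla z_k^\pm-P_k\PP\Div(z^\pm\otimes z^\mp)$. As $\Bes$ is an algebra contained in $L^\infty$, this gives $\|F_k^\pm(t)\|_2\lesssim R^22^{k(1-s_*)}$. Then \eqref{eq:quad} yields
\begin{equation}\label{eq:crude}
 \mu_k^2\lesssim R^2+TR^32^k .
\end{equation}

\emph{Removing the loss.} Let $\gamma_k:=2^{ks_*}\|z_k\|_{L^\infty_tL^2_x}$ and $\gamma_k^0:=2^{ks_*}\|z_k(0)\|_2$, so that $\sum\gamma_k\le R$. By \eqref{eq:quad} and \eqref{eq:Fbound},
\begin{equation}\label{eq:muk}
 \mu_k^2\lesssim(\gamma_k^0)^2+\tau\gamma_k\sum_{l\ge k-4}2^{-(l-k)s_*}\mu_l\sum_{j\le l+8}\mu_j .
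\end{equation}
Fix an integer $k_0$ and put
\[
 w_k:=\min\{1,2^{-2(k-k_0)/3}\},\qquad W:=\sum_kw_k\mu_k .
\]
Then $W<\infty$ by \eqref{eq:crude}. Uniformly in $k_0$, we have $w_l\lesssim w_j$ for $j\le l+8$, and $w_k\lesssim2^{2(l-k)/3}w_l$ for $l\ge k-4$. Multiplying \eqref{eq:muk} by $w_k^2$ therefore gives
\[
 (w_k\mu_k)^2\lesssim(\gamma_k^0)^2+\tau W\gamma_k\sum_{l\ge k-4}2^{-(l-k)(s_*-4/3)}w_l\mu_l .
\]
Since $s_*\ge\frac32>\frac43$, the last sum has $\ell^1_k$ norm $O(W)$. Take square roots, sum in $k$ and use Cauchy--Schwarz:
\[
 W\lesssim\|z(0)\|_{\Bes}+(\tau R)^{1/2}W\le\|z(0)\|_{\Bes}+c_1^{1/4}W .
\]
For small $c_1$ the last term is absorbed. Letting $k_0\to\infty$ proves the second inequality in \eqref{eq:apriori}. The first follows from \eqref{eq:lin}.

\emph{The gradient.} Apply \eqref{eq:trace} to $z_j^\pm$ with $\alpha=1$ and $h=0$, and sum in $j$. The left side of \eqref{eq:gradtrace} is at most $C\tau\sum_j\mu_j\le CC_1c_1^{1/2}$, which is at most $\frac18$ for small $c_1$.
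\end{proof}

The constant $c_1$ is now fixed.

\subsection{Differences and higher norms}

\begin{proposition}[stability in $L^2$]\label{prop:L2}
Two $(R,\kappa)$-admissible solutions on $[0,T]$ satisfy
\[
 \|\tilde z-z\|_{L^\infty_tL^2_x}\le2\|\tilde z(0)-z(0)\|_2 .
\]
\end{proposition}

\begin{proof}
We use \eqref{eq:diff}. Let $D_1$ be the norm $\|\delta^+\|_-$ formed with the flow $X^-$ of $z$. Let $D_2$ be the norm $\|\delta^-\|_+$ formed with the flow $\tilde X^+$ of $\tilde z$. Both are finite by \eqref{eq:lin}. Substitute $x=\tilde X^+(t,y)$ in the integral of $|G|^2$, and $x=X^-(t,y)$ in that of $|H|^2$. Then \eqref{eq:gradtrace}, for $\tilde z$ and for $z$ respectively, gives
\[
 T^{1/2}\|G\|_{L^2_{t,x}}\le\tfrac18D_2,\qquad T^{1/2}\|H\|_{L^2_{t,x}}\le\tfrac18D_1 .
\]
By \eqref{eq:diff} we have $\A^-\delta^+=-\PP G+\QQ H$ and $\tilde\A^+\delta^-=-\PP H+\QQ G$. Hence \eqref{eq:lin} yields $D_1+D_2\le\|\delta(0)\|_2+\frac14(D_1+D_2)$, and the claim follows.
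\end{proof}

\begin{proposition}[propagation of regularity]\label{prop:higher}
Let $m\ge1$ and $q\in\{1,2\}$, and let $\omega_k>0$ satisfy $2\omega_k\le\omega_{k+1}\le2^m\omega_k$. Every smooth $(R,\kappa)$-admissible solution obeys
\begin{equation}\label{eq:higher}
 \big\|\omega_k\|z_k\|_{L^\infty_tL^2_x}\big\|_{\ell^q}\le C(n,m)\big\|\omega_k\|z_k(0)\|_2\big\|_{\ell^q}.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:lin}, \eqref{eq:Fbound} and \eqref{eq:apriori},
\[
 a_k\le\|z_k(0)\|_2+C\tau R\sum_{l\ge k-4}a_l .
\]
For $l\ge k-4$ we have $\omega_k\le2^{4m}2^{k-l}\omega_l$. Young's inequality gives
\[
 \|\omega_ka_k\|_{\ell^q}\le\big\|\omega_k\|z_k(0)\|_2\big\|_{\ell^q}+C_m\tau R\,\|\omega_ka_k\|_{\ell^q}.
\]
The left side is finite by \eqref{eq:lin} and smoothness. If $C_m\tau R\le\frac12$ we obtain \eqref{eq:higher} with constant $2$. In general, divide $[0,T]$ into $M\ge2$ equal intervals. By Proposition~\ref{prop:trans} the solution is $(R,\kappa/2)$-admissible on each of them, and there $\tau R\le(2c_1/M)^{1/2}$. Choose $M=M(n,m)$ large and iterate.
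\end{proof}

\subsection{Proof of Theorem~\ref{thm:wp}}
Let $c:=c_1/(8C_1^2)$, so that $T(2C_1R)^2=c_1\kappa/2$. Write $\Esp=B^s_{2,q}$, where $(s,q)=(s_*,1)$, or $s>s_*$ and $q=2$.

\emph{Existence and clause \textup{(1)}.} Let $z^N$ be the maximal smooth solution with datum $S_N\zin$. This datum has norm at most $R$ in $\Bes$, and for large $N$ its magnetic field has modulus at least $\kappa/2$. The function $T'\mapsto\|z^N\|_{\Bes_{T'}}$ is continuous and is at most $R$ at $T'=0$. As long as it is at most $2C_1R$ and $T'\le T$, the solution is $(2C_1R,\kappa/2)$-admissible on $[0,T']$. Then \eqref{eq:apriori} improves the bound to $C_1R$, and \eqref{eq:higher} bounds every Sobolev norm. Hence $z^N$ exists on $[0,T]$, with $\|z^N\|_{\Bes_T}\le C_1R$.

By Proposition~\ref{prop:L2}, $z^N$ converges in $C([0,T];L^2)$, and by interpolation it converges uniformly. The limit $z$ is a solution with datum $\zin$, and $\|z\|_{\Bes_T}\le C_1R$ by Fatou's lemma. It is $(C_1R,\kappa)$-admissible, so $|B|\ge\kappa/2$. Estimate \eqref{eq:higher} passes to the limit as well. For $\omega_k=2^{ks}$ it gives the bound in clause (1), and it shows that $\sum z_k$ converges in $\Esp$ uniformly in time. Thus $z\in C([0,T];\Esp)$. The same holds for $p$, because $\Esp$ is an algebra on which the Riesz transforms are bounded.

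\emph{Clause \textup{(2)}.} Consider first the smooth solutions $z^N$. By \eqref{eq:gradtrace} and Gronwall's lemma, their flows $X^\pm(t)$ and the inverses of these are $\mathrm e^{1/8}$-Lipschitz. By Lemma~\ref{lem:lines},
\[
 X(t)=X^+(t)\circ X^+(t/2)^{-1}\circ X^-(t/2).
\]
So the flow of $v^N$ and its inverse have Lipschitz constant at most $\mathrm e^{3/8}<2$. They are also Lipschitz in time, uniformly in $N$. Along a subsequence both converge locally uniformly, and the Jacobian matrices converge weakly-$*$ in $L^\infty$. Since $z^N\to z$ uniformly, volume preservation and the identities in clause (2) pass to the limit.

\emph{Clause \textup{(3)}.} By \eqref{eq:class} we may pair \eqref{eq:els} with $z^\pm$. Hence $\|z^+\|_2^2$ and $\|z^-\|_2^2$ are constant. The energy is one quarter of their sum, and the cross helicity is one quarter of their difference.

\emph{Clause \textup{(4)}.} Let $\tilde z\in\Bes_{T'}$ be another solution, and let $[0,t_0]$ be the largest interval on which $\tilde z=z$. Suppose $t_0<T'$, and let $R'$ bound the norms of both solutions in $\Bes_{T'}$. Since $|B(t_0,\cdot)|\ge\kappa/2$, both are $(R',\kappa/2)$-admissible on a short interval starting at $t_0$. They agree there by Proposition~\ref{prop:L2}, which is a contradiction.

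\emph{Clause \textup{(5)}.} The $L^2$ bound is Proposition~\ref{prop:L2}. For continuity we use slowly growing weights, as in Koch and Tzvetkov \cite{KT}. Let $\zin^i\to\zin$ in $\Esp$, with all data in $\mathcal D_{R,\kappa}$. Choose $0=k_0<k_1<\cdots$ such that, for $j\ge1$ and each of these data, the $\ell^q$ norm of $(2^{ks}\|P_k\,\cdot\,\|_2)_{k\ge k_j}$ is at most $4^{-j}$. Put $\omega_k:=2^j2^{ks}$ for $k_j\le k<k_{j+1}$. This weight is allowed in \eqref{eq:higher} with $m=s+1$, and the right side of \eqref{eq:higher} is bounded uniformly over the data. So the frequencies $k\ge k_j$ of all the solutions contribute $O(2^{-j})$ to the norm of $C([0,T];\Esp)$. The frequencies $k<k_j$ converge by the $L^2$ bound. Hence $z^i\to z$ in $C([0,T];\Esp)$. \qed

\section{Norm Inflation at and below the Threshold}\label{sec:low}

\subsection{Preliminaries}
The inflation points form a closed subset of $H^s$, and divergence-free $C_c^\infty$ fields are dense among divergence-free $H^s$ fields. Also, it is enough to obtain \eqref{eq:inflation} for small $\eps$ and with $C\eps$ in the first inequality, where $C$ does not depend on $\eps$. We need three standard tools. The last two have counterparts in \cite{BL}.

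\begin{lemma}[approximate solutions]\label{lem:approx}
Let $m>\frac n2+1$ be an integer and $T,M>0$. There are $\eta_0,C>0$, depending only on $n,m,T,M$ and not on $\Binf$, with the following property. Let $u^\pm\in C^1([0,T];H^\infty)$ and $\zin\in H^\infty$ be divergence-free, with $\|u\|_{L^\infty_tW^{m+1,\infty}_x}\le M$. Set
\[
 \mathcal R^\pm:=(\partial_t\mp\Binf\cdot\nabla)u^\pm+\PP(u^\mp\cdot\nabla u^\pm),\qquad
 \eta:=\|\zin-u(0)\|_{H^m}+\|\mathcal R\|_{L^1_tH^m_x}.
\]
If $\eta\le\eta_0$, the smooth solution with datum $\zin$ exists on $[0,T]$ and $\|z-u\|_{L^\infty_tH^m_x}\le C\eta$.
\end{lemma}

\begin{proof}
The difference $\delta=z-u$ solves
\[
 (\partial_t\mp\Binf\cdot\nabla)\delta^\pm+\PP\big((u^\mp+\delta^\mp)\cdot\nabla\delta^\pm+\delta^\mp\cdot\nabla u^\pm\big)=-\mathcal R^\pm .
\]
In the $H^m$ energy estimate the term with $\Binf$ and the top-order transport term vanish. Placing all derivatives of $u$ in $L^\infty$, we get
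\[
 \frac d{dt}\|\delta\|_{H^m}\le C(M+\|\delta\|_{H^m})\|\delta\|_{H^m}+C\|\mathcal R\|_{H^m}.
\]
Gronwall's lemma and a continuity argument finish the proof.
\end{proof}

\begin{lemma}[superposition at a distance]\label{lem:super}
Let $z^1,z^2$ be smooth solutions on $[0,T]$. For large $|x_0|$, the datum $z^1(0)+z^2(0,\cdot-x_0)$ generates a smooth solution $z$ on $[0,T]$. For each $t$, each $s\ge0$ and each sign,
\[
 \|z^\pm(t)\|_{H^s}^2\longrightarrow\|z^{1,\pm}(t)\|_{H^s}^2+\|z^{2,\pm}(t)\|_{H^s}^2\qquad(|x_0|\to\infty).
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:approx}, with $m\ge s$, to $u=z^1+z^2(\cdot-x_0)$. The residual consists of the cross terms. These tend to zero in $H^m$ at each time, and hence in $L^1_tH^m_x$ by dominated convergence. Finally, the translates of $z^2(t)$ tend to zero weakly in $H^s$.
\end{proof}

\begin{lemma}[lacunary sums]\label{lem:lacunary}
Let $d\ge1$ and let $g\in C_c^\infty(\Real^d)$, scalar or vector valued, be linear near the origin. For an integer $J\ge1$ put
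\[
 K:=J^{1/4},\qquad g^J:=J^{-3/4}\sum_{j=1}^J2^{-j}g(2^j\cdot).
\]
Then $g^J=Kg$ near the origin, $\|g^J\|_{H^{1+d/2}}\le C_gK^{-1}$, and $\|g^J\|_{B^{1+d/2}_{2,1}}\le C_gK$.
\end{lemma}

\begin{proof}
The first claim is clear. For $\sigma\ge0$ we have $\|2^{-j}g(2^j\cdot)\|_{H^\sigma}\le2^{j(\sigma-1-d/2)}\|g\|_{H^\sigma}$. Taking $\sigma=\frac d2$ and $\sigma=\frac d2+2$ gives
\[
 2^{k(1+d/2)}\|P_kg^J\|_2\lesssim_g J^{-3/4}\sum_{j=1}^J2^{-|k-j|}.
\]
The right side has $\ell^2_k$ norm $O(J^{-1/4})$ and $\ell^1_k$ norm $O(J^{1/4})$.
\end{proof}

\subsection{A wave packet in a parallel shear}
Write $x=(x_1,x')$ with $x'=(x_2,\dots,x_n)$, and let $\nabla'$, $\Delta'$ act in $x'$. Apply Lemma~\ref{lem:lacunary} on $\Real^{n-1}$ to $g=\partial_2(\frac12x_2^2\varphi(0,x'))$, and call the result $f:=g^J$. Since $1+\frac{n-1}2=s_*$,
\begin{equation}\label{eq:f}
 f=\partial_2h\ \text{ for some }h\in C_c^\infty(\Real^{n-1}),\qquad f=Kx_2\ \text{ near }0,\qquad\|f\|_{H^{s_*}}\le CK^{-1}.
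\end{equation}
Choose a real $\psi\in C_c^\infty(\Real^{n-1})$ with $\|\psi\|_2=1$, supported where $f=Kx_2$.

For $N\ge1$ let $\nabla_N:=(\ii N,\nabla')$. Let $\Pi$ be the orthogonal projection of $L^2(\Real^{n-1};\mathbb C^n)$ onto the fields with $\nabla_N\cdot A=0$. Explicitly,
\begin{equation}\label{eq:Pi}
 (\mathrm{Id}-\Pi)A=\nabla_N(\Delta'-N^2)^{-1}\nabla_N\cdot A,\qquad\|(\mathrm{Id}-\Pi)A\|_2\le N^{-1}\|\nabla_N\cdot A\|_2 .
\end{equation}
Define $A=A(t,x')$ by
\begin{equation}\label{eq:A}
 \partial_tA+\ii N\,\Pi(fA)=0,\qquad A(0)=\frac{\ii}N\,\partial_2\psi\,e_1+\psi\,e_2 .
\end{equation}
The generator is bounded on every $H^m$, so $A\in C^\infty(\Real;H^\infty)$. We have $\nabla_N\cdot A=0$ at all times. Since $f$ is real, $\|A(t)\|_2$ is constant.

\begin{lemma}[growth of the packet]\label{lem:packet}
For fixed $J$, $\psi$ and $s,t>0$,
\[
 \lim_{N\to\infty}N^{-s}\|(N^2-\Delta')^{s/2}A(0)\|_2=1,\qquad
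 \liminf_{N\to\infty}N^{-s}\|(N^2-\Delta')^{s/2}A(t)\|_2\ge\Big(\frac{Kt}2\Big)^s .
\]
\end{lemma}

\begin{proof}
The first limit follows from dominated convergence. For the second, set
\[
 \xi(t):=e_1-Kte_2,\qquad b(t):=\frac{Kte_1+e_2}{\sqrt{1+K^2t^2}},\qquad
 E:=\mathrm e^{-\ii NKtx_2}\psi,\qquad\tilde A:=E\,b .
\]
Then $b\perp\xi$ and $\dot b$ is parallel to $\xi$. Also $\partial_tE=-\ii NfE$, and $\nabla_NE=\ii N\xi E+O(1)$ in $L^2$. With the Hermitian product of $L^2$,
\[
 \frac d{dt}\langle A,\tilde A\rangle=\big\langle\ii N(\mathrm{Id}-\Pi)(fA),(\mathrm{Id}-\Pi)\tilde A\big\rangle+\langle A,E\dot b\rangle .
\]
Both $\nabla_N\cdot(fA)=A\cdot\nabla f$ and $\nabla_N\cdot\tilde A$ are $O(1)$ in $L^2$. By \eqref{eq:Pi} the first term is $O(1/N)$. The second is also $O(1/N)$, because $\xi E=(\ii N)^{-1}\nabla_NE+O(1/N)$ and $A$ is orthogonal to $\nabla_NE$. Thus $\langle A(t),\tilde A(t)\rangle\to1$. As $\|\tilde A(t)\|_2=1$ and $\|A(t)\|_2\to1$, it follows that $\|A(t)-\tilde A(t)\|_2\to0$. The Fourier transform of $E(t)$ is that of $\psi$ translated by $-NKte_2$. So the $L^2$ mass of $\widehat A(t)$ in $\{|\xi'|\ge NKt/2\}$ tends to $1$.
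\end{proof}

\subsection{The nonlinear construction}

\begin{proposition}[inflation at every datum]\label{prop:low}
Let $0<s\le s_*$. Every divergence-free $\zin\in C_c^\infty$ is an inflation point of $H^s$. The solutions in \eqref{eq:inflation} can be chosen with the same initial magnetic field as $\zin$.
\end{proposition}

\begin{proof}
By a rotation and the symmetry $(v,B)\mapsto a\,(v,B)(at,x)$ we may assume $\Binf=e_1$. Fix $\eps\in(0,1)$ so small that the smooth solution with datum $\zin$ exists on $[0,\eps]$, and put $t_*:=\eps$. We first work with the background field $\lambda e_1$, where $\lambda$ is large, and rescale at the end. The parameters are chosen in the order $J,N,\lambda$.

\emph{Step 1: the ansatz.} Fix real functions $\chi\in C_c^\infty(\Real)$ and $\zeta\in C_c^\infty((-1,1))$, with $\chi=1$ on $[-3,3]$ and $\|\zeta\|_2=1$. For $0\le t\le1$ let
\[
 D^\pm:=\partial_t\mp\lambda\partial_1,\qquad\theta_\pm:=N(x_1\pm\lambda t),\qquad\rho_\pm:=\frac{x_1}\lambda\pm t .
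\]
Then $D^\pm\theta_\pm=D^\pm\rho_\pm=0$ and $D^\pm\theta_\mp=\mp2N\lambda$. With $f,h,A$ from \eqref{eq:f} and \eqref{eq:A}, and $A_1$ the first component of $A$, define
\begin{align*}
 w^\pm&:=\chi(\rho_\pm)f\,e_1-\lambda^{-1}\chi'(\rho_\pm)h\,e_2,\\
 V^\pm&:=\mathrm e^{\ii\theta_\pm}\Big(\zeta(\rho_\pm)A+\frac{\zeta'(\rho_\pm)}{\ii N\lambda}(A-A_1e_1)\Big),\\
 u^\pm&:=w^\pm+\eps N^{-s}\re V^\pm .
\end{align*}
These fields are divergence-free, because $f=\partial_2h$ and $\nabla_N\cdot A=0$. They are bounded in every $L^\infty_tW^{m,\infty}_x$, uniformly in $\lambda\ge1$. Moreover $u^+(0)=u^-(0)\in C_c^\infty$.

\emph{Step 2: the residual.} In this step $J$ and $N$ are fixed. We write $\mathcal O$ for any term which is $O(\lambda^{-1/2})$ in $L^\infty(0,1;H^m)$ for every $m$. Call a function \emph{slow} if it has the form $Y(t,x_1/\lambda,x')$, with $Y\in C^\infty([0,1];H^\infty(\Rn))$ independent of $\lambda$. A slow function is $O(\lambda^{1/2})$ in every $H^m$, and $D^\pm$ maps slow functions to slow functions. In particular, $\lambda^{-1}\mathrm e^{\ii(j\theta_++k\theta_-)}$ times a slow function is $\mathcal O$.

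For the jet we have $D^\pm w^\pm=0$ and $w^\mp\cdot\nabla w^\pm=\mathcal O$. Next, $\chi(\rho_\mp)=1$ on the support of $\zeta(\rho_\pm)$. By \eqref{eq:Pi} and \eqref{eq:A}, $\partial_tA+\ii NfA=\nabla_N\varpi$ for a scalar $\varpi\in C^\infty(\Real;H^\infty(\Real^{n-1}))$. Hence
\[
 D^\pm V^\pm+w^\mp\cdot\nabla V^\pm
 =\mathrm e^{\ii\theta_\pm}\zeta(\rho_\pm)(\partial_tA+\ii NfA)+\mathcal O
 =\nabla\big(\mathrm e^{\ii\theta_\pm}\zeta(\rho_\pm)\varpi\big)+\mathcal O .
\]
The remaining interaction has the form
\[
 \eps N^{-s}(\re V^\mp)\cdot\nabla u^\pm=\sum_{|j|\le1}\sum_{|k|=1}\mathrm e^{\ii(j\theta_\pm+k\theta_\mp)}Y^\pm_{jk}+\mathcal O
\]
with slow coefficients $Y^\pm_{jk}$. It is not small, but it is non-resonant since $k\ne0$. We remove it by a corrector, as in the theory of fast singular limits \cite{Schochet}. Namely, it equals $D^\pm r^\pm+\mathcal O$, where
\[
 r^\pm:=\re\sum_{|j|\le1}\sum_{|k|=1}\frac{\mathrm e^{\ii(j\theta_\pm+k\theta_\mp)}}{\mp2\ii kN\lambda}\,Y^\pm_{jk}=\mathcal O .
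\]
Add these identities and apply $\PP$, which annihilates gradients and commutes with $D^\pm$:
\[
 D^\pm(u^\pm-\PP r^\pm)+\PP(u^\mp\cdot\nabla u^\pm)=\mathcal O .
\]
Replacing $u$ by $u-\PP r$ in the quadratic term changes it by $\mathcal O$. So Lemma~\ref{lem:approx} applies to $u-\PP r$, with constants independent of $\lambda$. For large $\lambda$, the smooth solution $z^\lambda$ with background $\lambda e_1$ and datum $u(0)$ exists on $[0,1]$, and
\begin{equation}\label{eq:close}
 z^\lambda=u+\mathcal O .
\end{equation}

\emph{Step 3: the norms.} Let $\vartheta\in C_c^\infty(\Real)$, $Y\in H^\infty(\Real^{n-1})$, $\sigma\ge0$ and $a\in\Real$. Plancherel's theorem and dominated convergence give
\[
 \lim_{\lambda\to\infty}\lambda^{-1/2}\big\|\mathrm e^{\ii ax_1}\vartheta(x_1/\lambda)Y(x')\big\|_{\dot H^\sigma}=\|\vartheta\|_2\,\|(a^2-\Delta')^{\sigma/2}Y\|_2 .
\]
If $a\ne0$, the frequencies with $a\xi_1<0$ do not contribute to the limit. For a lower bound on $\re V^+=\frac12(V^++\overline{V^+})$ we may therefore restrict to $\xi_1>0$ and discard $\overline{V^+}$. Combine this with \eqref{eq:f}, \eqref{eq:close} and Lemma~\ref{lem:packet}. For each $J$ and all large $N$,
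\begin{align*}
 \limsup_{\lambda\to\infty}\lambda^{-1/2}\|z^{\lambda,\pm}(0)\|_{H^s}&\le C(K^{-1}+\eps),\\
 \liminf_{\lambda\to\infty}\lambda^{-1/2}\|z^{\lambda,+}(t_*)\|_{\dot H^s}&\ge\frac\eps4\Big(\frac{K\eps}2\Big)^s-CK^{-1},
\end{align*}
where $C$ depends only on $n$, $s$ and $\chi$. Choose $J$ so that $K^{-1}\le\eps$ and the last right side is at least $3/\eps$. Then fix $N$, and finally $\lambda\ge1$, so that
\begin{equation}\label{eq:twobounds}
 \lambda^{-1/2}\|z^{\lambda,\pm}(0)\|_{H^s}\le3C\eps,\qquad\lambda^{-1/2}\|z^{\lambda,+}(t_*)\|_{\dot H^s}\ge2/\eps .
\end{equation}

\emph{Step 4: rescaling and superposition.} The pair $\check z(t,x):=\lambda^{-1}z^\lambda(t,\lambda x)$ is a smooth solution with background $e_1$. Since $s-1-\frac n2=s-s_*-\frac12$, \eqref{eq:twobounds} gives
\[
 \|\check z^\pm(0)\|_{H^s}\le3C\eps\,\lambda^{s-s_*},\qquad\|\check z^+(t_*)\|_{H^s}\ge2\eps^{-1}\lambda^{s-s_*}.
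\]
Let $L:=\lceil\lambda^{2(s_*-s)}\rceil$. Because $s\le s_*$, we have $1\le L^{1/2}\lambda^{s-s_*}\le\sqrt2$. Start from the solution with datum $\zin$, and add $L$ widely separated translates of $\check z$ by repeated use of Lemma~\ref{lem:super}. We obtain a smooth solution $z$ on $[0,t_*]$ with $z(0)\in C_c^\infty$,
\[
 \|z(0)-\zin\|_{H^s}\le12C\eps,\qquad\|z^+(t_*)\|_{H^s}\ge1/\eps .
\]
Since $\check z^+(0)=\check z^-(0)$, only the initial velocity has been changed.
\end{proof}

\section{Norm Inflation at a Magnetic Null}\label{sec:null}

In this section $s_*<s\le\frac n2+1$. Fix $r\in[2,\infty)$ with $1+\frac nr<s$, and let $\Lsp:=B^{1+n/r}_{r,1}$. Bernstein's inequality gives the embeddings $B^{1+n/2}_{2,1}\subset\Lsp\subset W^{1,\infty}$.

\subsection{Unbalanced data}
If only one Els\"asser field is large, of size $K$, the solution lives much longer than $1/K$. For related uses of the Els\"asser structure in lifespan bounds and continuation criteria, see Cobb and Fanelli \cite{CF1,CF2}.

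\begin{lemma}[lifespan of unbalanced data]\label{lem:unbalanced}
Given $\Lambda,M\ge1$, there are $\Lambda'$ and $K_0$ with the following property. If $K\ge K_0$ and a divergence-free $H^\infty$ datum satisfies $\|z^+(0)\|_{\Lsp}\le\Lambda$ and $\|z^-(0)\|_{\Lsp}\le\Lambda K$, then the smooth solution exists on $[0,M/K]$, and there
\[
 \|z^+(t)\|_{\Lsp}\le\Lambda',\qquad\|z^-(t)\|_{\Lsp}\le2\Lambda K .
\]
\end{lemma}

\begin{proof}
By Bernstein's inequality, \eqref{eq:hypprod} holds at each time with $\mathcal N=L^r$, $\nu=n/r$, $a_j^\pm=\|z_j^\pm\|_r$ and $\Gamma=C$. Summing \eqref{eq:source} gives
\[
 \sum_k2^{k(1+n/r)}\|F_k^\pm\|_r\lesssim\|z^+\|_{\Lsp}\|z^-\|_{\Lsp}.
\]
The flows preserve the $L^r$ norm, so \eqref{eq:Fk} yields
\[
 \|z^\pm(t)\|_{\Lsp}\le\|z^\pm(0)\|_{\Lsp}+C\int_0^t\|z^+\|_{\Lsp}\|z^-\|_{\Lsp}\,dt' .
\]
As long as $t\le M/K$ and $\|z^-\|_{\Lsp}\le2\Lambda K$, Gronwall's lemma gives $\|z^+\|_{\Lsp}\le\Lambda':=\Lambda\mathrm e^{2C\Lambda M}$. A second application gives $\|z^-\|_{\Lsp}\le\Lambda K\mathrm e^{C\Lambda'M/K}$, which is less than $2\Lambda K$ for large $K$. Both bounds therefore persist. They control $\|\nabla z\|_\infty$, so the solution exists up to time $M/K$.
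\end{proof}

\subsection{Straining a packet at the null}

\begin{proposition}[inflation at a zero of the field]\label{prop:null}
Let $s_*<s\le\frac n2+1$. Let $\zin\in C_c^\infty$ be divergence-free, with $B_0(0)=0$. Then $\zin$ is an inflation point of $H^s$.
\end{proposition}

\begin{proof}
Fix $\eps\in(0,1)$, and choose $M\ge1$ with $\eps(\mathrm e^M/8)^s\ge2/\eps$. Write $\nabla^\perp:=e_1\partial_2-e_2\partial_1$ and $\Sigma:=\operatorname{diag}(1,-1,0,\dots,0)$. The field $g:=\nabla^\perp(x_1x_2\varphi(x))$ is divergence-free and equals $\Sigma x$ near the origin. Let $g^J$ and $K$ be as in Lemma~\ref{lem:lacunary} with $d=n$, and put $t_*:=M/K$. For a real $\psi\in C_c^\infty(\Rn)$ with $\|\psi\|_2=1$, let
\[
 \alpha_N:=N^{-1}\nabla^\perp(\psi\sin Nx_2)=\psi\cos(Nx_2)\,e_1+N^{-1}\sin(Nx_2)\nabla^\perp\psi .
\]
We compare the smooth solutions $z$ and $\tilde z$ with data
\[
 z(0)=(\zin^+,\ \zin^-+g^J),\qquad\tilde z(0)=(\zin^++\eps N^{-s}\alpha_N,\ \zin^-+g^J).
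\]
The parameters are chosen in the order $J,\psi,N$.

As $N\to\infty$ we have $N^{-s}\|\alpha_N\|_{H^s}\to2^{-1/2}$. By interpolation between Sobolev norms of integer order, $N^{-s}\|\alpha_N\|_{\Lsp}=O(N^{1+n/r-s})\to0$. Hence, for large $J$ and then large $N$, both data are within $2\eps$ of $\zin$ in $H^s$, and $t_*\le\eps$. Both also satisfy the hypotheses of Lemma~\ref{lem:unbalanced}, with a constant $\Lambda$ independent of $J,\psi,N$. So both solutions exist on $[0,t_*]$ and obey the bounds of that lemma.

\emph{Step 1: the deformation.} Let $X^\pm$ be the flows of $z$. The initial magnetic field of $z$ is $B_0-\frac12g^J$. It vanishes at the origin, where its Jacobian matrix is $dB_0(0)-\frac K2\Sigma$. Lemma~\ref{lem:lines} gives
\[
 dX^-(t_*,0)=dX^+(t_*,0)\exp\Big(M\Sigma-\frac{2M}K\,dB_0(0)\Big).
\]
Since $\int_0^{t_*}\|\nabla z^+\|_\infty\,dt\le C\Lambda'M/K$, this matrix tends to $\mathrm e^{M\Sigma}$ as $J\to\infty$. Define a phase $\phi$ by $\phi(t,X^-(t,y))=y_2$. Then $\A^-\phi=0$ and $(\nabla\phi)\circ X^-=(dX^-)^{-\top}e_2\ne0$. Note that $\mathrm e^{-M\Sigma}e_2=\mathrm e^Me_2$. So for large $J$, and $\psi$ supported close enough to the origin,
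\begin{equation}\label{eq:phase}
 |\nabla\phi(t_*,\cdot)|\ge\tfrac12\mathrm e^M\qquad\text{on }X^-(t_*,\supp\psi).
\end{equation}

\emph{Step 2: the difference in $L^2$.} We use \eqref{eq:diff}, with $\delta,\pi,G,H$ all divided by $\eps N^{-s}$. Thus $\delta^+(0)=\alpha_N$ and $\delta^-(0)=0$, and $\|\alpha_N\|_2\le\frac34$ for large $N$. The energy estimates are
\[
 \frac d{dt}\|\delta^+\|_2\le\|G\|_2\le C\Lambda'\|\delta^-\|_2,\qquad\frac d{dt}\|\delta^-\|_2\le\|H\|_2\le C\Lambda K\|\delta^+\|_2 .
\]
If $K\ge\Lambda'$, they give $\|\delta\|_2\le\mathrm e^{C\Lambda M}$ on $[0,t_*]$. Therefore, for $J$ large independently of $\psi$ and $N$,
\begin{equation}\label{eq:Gsmall}
 \int_0^{t_*}\|G\|_2\,dt\le\frac{C\Lambda'M\mathrm e^{C\Lambda M}}K\le\frac18,\qquad\sup_{t\le t_*}\|\delta^+(t)\|_2\le1 .
\end{equation}
We now fix $J$ and $\psi$. By the two formulas for the pressure in \eqref{eq:diff}, $\|\pi(t)\|_{H^1}$ is bounded uniformly in $t$ and $N$.

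\emph{Step 3: an oscillating test field.} We use a geometric optics ansatz, in the spirit of \cite{FV,LH}, but only as a test field. Define $b(t,x)$ by the linear equation along the trajectories of $X^-$
\[
 \A^-b=\varrho\,\nabla\phi,\qquad\varrho:=\frac{(b\cdot\nabla Z^-)\cdot\nabla\phi}{|\nabla\phi|^2},\qquad b(0)=\psi\,e_1 .
\]
It is smooth, independent of $N$, and supported in $X^-(t,\supp\psi)$. From $\A^-\partial_i\phi=-\partial_iZ^-\cdot\nabla\phi$ we get $\A^-(b\cdot\nabla\phi)=0$. Hence $b\cdot\nabla\phi=0$. It follows that $\A^-|b|^2=0$ and $\|b(t)\|_2=1$. The field $\Psi:=b\cos N\phi$ satisfies
\[
 \Div\Psi=(\Div b)\cos N\phi,\qquad\A^-\Psi=N^{-1}\big(\nabla(\varrho\sin N\phi)-\sin(N\phi)\nabla\varrho\big).
\]
Since $\delta^+$ and $Z^-$ are divergence-free, \eqref{eq:diff} gives
\begin{equation}\label{eq:pairing}
 \frac d{dt}\langle\delta^+,\Psi\rangle=-\langle G,\Psi\rangle+\langle\pi,(\Div b)\cos N\phi\rangle-N^{-1}\langle\delta^+,\sin(N\phi)\nabla\varrho\rangle .
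\end{equation}
Write $\cos N\phi=N^{-1}|\nabla\phi|^{-2}\nabla\phi\cdot\nabla\sin N\phi$ and integrate by parts. For $u\in H^1$ and $\beta\in C_c^\infty$, both scalar or both vector valued, this gives
\begin{equation}\label{eq:ibp}
 |\langle u,\beta\cos N\phi\rangle|\le N^{-1}\Big(\Big\|\frac\beta{|\nabla\phi|}\Big\|_2\|\nabla u\|_2+C_{\beta,\phi}\|u\|_2\Big).
\end{equation}
So the last two terms of \eqref{eq:pairing} are $O(1/N)$, uniformly in time. At $t=0$ the pairing tends to $\frac12$. By \eqref{eq:Gsmall}, for large $N$,
\[
 \langle\delta^+(t_*),\Psi(t_*)\rangle\ge\tfrac13 .
\]

\emph{Step 4: conclusion.} Apply \eqref{eq:ibp} at time $t_*$, with $u=\delta^+$ and $\beta=b$. By \eqref{eq:phase} and \eqref{eq:Gsmall},
\[
 \tfrac13\le2\mathrm e^{-M}N^{-1}\|\nabla\delta^+(t_*)\|_2+O(1/N).
\]
Hence $\|\nabla\delta^+(t_*)\|_2\ge N\mathrm e^M/8$ for large $N$. Since $s>1$, we have $\|\nabla\delta^+\|_2^s\le\|\delta^+\|_2^{s-1}\|\delta^+\|_{H^s}\le\|\delta^+\|_{H^s}$. Undoing the normalisation,
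\[
 \|\tilde z^+(t_*)-z^+(t_*)\|_{H^s}\ge\eps(\mathrm e^M/8)^s\ge2/\eps .
\]
At least one of $z(t_*)$ and $\tilde z(t_*)$ therefore has $H^s$ norm at least $1/\eps$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ill}}
In case (a), approximate the datum by divergence-free $C_c^\infty$ data and apply Proposition~\ref{prop:low}. If $B_0-\Binf\in C_c^\infty$, only $v_0$ needs to be approximated, and this gives the last assertion of the theorem.

In case (b), translate so that $B_0(0)=0$. Approximate $\zin$ in $H^s$ by divergence-free $C_c^\infty$ data, with magnetic fields $B_0^i$. Since $s>n/2$, we have $B_0^i(0)\to0$. Fix divergence-free fields $W_1,\dots,W_n\in C_c^\infty$ with $W_a(0)=e_a$, and subtract $\sum_a(B_0^i(0)\cdot e_a)W_a$ from $B_0^i$. The corrected data still converge to $\zin$, and their magnetic fields vanish at the origin. They are inflation points by Proposition~\ref{prop:null}, and hence so is $\zin$.

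Suppose finally that neither (a) nor (b) holds. If $s>\frac n2+1$, then \eqref{eq:classical} bounds all smooth solutions starting near $\zin$ on a common time interval. Otherwise $s>s_*$ and $\inf|B_0|>0$. A neighbourhood of $\zin$ among divergence-free $H^s$ data is then contained in some $\mathcal D_{R,\kappa}$, and clauses (1) and (4) of Theorem~\ref{thm:wp} give such a bound. In both cases \eqref{eq:inflation} fails for small $\eps$. \qed

\section{List of Symbols}

\begin{center}\small
\begin{tabular}{@{}lll@{}}
\hline
\emph{symbol}&\emph{meaning}&\emph{where}\\ \hline
$Z^\pm,\ z^\pm,\ \A^\pm$&Els\"asser fields, their decaying parts, transport operators&\eqref{eq:els}\\
$s_*,\ \Bes,\ \Bes_T$&the exponent $\frac{n+1}2$ and the endpoint spaces&\S1\\
$R,\ \kappa,\ \mathcal D_{R,\kappa}$&bound in $\Bes$, lower bound for $|B_0|$, class of data&\S\ref{ssec:main}\\
$X,\ X^\pm,\ \Phi$&flows of $v$, $Z^\pm$ and $B_0$&Lemma~\ref{lem:lines}\\
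$z_k^\pm,\ F_k^\pm$&dyadic pieces and their source terms&\eqref{eq:Fk}\\
$\|\cdot\|_\pm$&maximal $L^2$ norms along $X^\pm$&\S\ref{sec:bilinear}\\
$g^J,\ K$&lacunary sum and the factor $J^{1/4}$&Lemma~\ref{lem:lacunary}\\
$\Lsp$&the space $B^{1+n/r}_{r,1}$&\S\ref{sec:null}\\ \hline
\end{tabular}
\end{center}

\end{document}
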